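\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\kp}{k_{\parallel}}
\newcommand{\pa}{\partial^\alpha}

\begin{document}

\title[Ideal MHD with Heat Conduction Alone]
{Global Classical Solutions beyond the Shizuta--Kawashima Condition: Ideal MHD with Heat Conduction Alone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35L45, 35B40, 76W05}
\keywords{Ideal MHD, Heat Conduction, Shizuta--Kawashima Condition, Global Classical Solutions.}

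\begin{abstract}
We prove that heat conduction, without viscosity, resistivity or friction, prevents small smooth solutions of periodic compressible MHD from breaking down. In two dimensions this holds for almost every direction of the mean field, even if heat flows only along field lines. It also holds for a field parallel to an axis, under reflection symmetry and a mass--flux condition, and in three dimensions for almost every mean field and rotation vector. The same argument shows that, on almost every flat torus, a general partially dissipative system has global small solutions once the Shizuta--Kawashima condition holds at a single frequency. The proof combines a Poincar\'e type inequality with a time-weighted estimate.
\end{abstract}

\maketitle

\section{Introduction}

In a hot dilute plasma, heat conduction is usually the strongest dissipative process, and it acts mainly along the magnetic field \cite{Br}. A natural model is then ideal magnetohydrodynamics (MHD) with a heat flux. Since only one scalar unknown is dissipated, it is not clear whether even small smooth waves can avoid forming shocks. We study this question for the system
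\begin{equation}\label{mhd}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u+\Omega\times u)+\nabla\big(\rho T+\tfrac12|B|^2\big)=B\cdot\nabla B,\\
B_t+u\cdot\nabla B+B\dv u=B\cdot\nabla u,\qquad \dv B=0,\\
c_v\rho(T_t+u\cdot\nabla T)+\rho T\dv u=-\dv q,
\end{cases}
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, $d=2,3$, with
\[
q=-\kappa(\rho,T)\Big(\sigma\nabla T+(1-\sigma)\frac{B\cdot\nabla T}{|B|^2}B\Big),\qquad 0\le\sigma\le1 .
\]
Here $\rho$ is the density, $T$ the temperature, $u\in\R^d$ the velocity and $B\in\R^d$ the magnetic field. The specific heat $c_v$ is a positive constant and $\kappa$ is smooth and positive. The choice $\sigma=1$ is Fourier's law, and $\sigma=0$ is purely field-aligned conduction. The constant vector $\Omega$ is twice the angular velocity of the frame, and $\Omega=0$ when $d=2$.

We sort the earlier work by the source of dissipation.

\smallskip\noindent\textbf{1. Viscosity.}
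For viscous non-resistive compressible MHD on the torus, global small solutions were obtained by Wu and Zhu \cite{WZhu} in two dimensions, and by Wu and Zhai \cite{WZhai} in three dimensions near a Diophantine field. Recent papers treat gases without heat conduction \cite{QSWX} and rational fields \cite{LLWX}.

\smallskip\noindent\textbf{2. Resistivity or friction.}
Zhou and Zhu \cite{ZZ} solved the inviscid resistive incompressible system on $\T^2$ for small data with a reflection symmetry. Chen, Zhang and Zhou \cite{CZZ} replaced symmetry by a Diophantine condition on the field. For compressible inviscid flows, Wang and Xin \cite{WX} (in a strip) and Wu, Xu and Zhai \cite{WXZ} (on $\T^3$) used resistivity together with heat conduction. Li and Qiao \cite{LQ} used resistivity alone in the isentropic case. Qiao, Wu, Xu and Zhai \cite{QWXZ} treated ideal compressible MHD with a friction term in the momentum equation.

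\smallskip\noindent\textbf{3. Heat conduction alone.}
In one dimension heat conduction keeps small solutions smooth \cite{Sl}, but not large ones \cite{DH}. Wang and Xin \cite{WX} point out that global well-posedness is unknown for inviscid heat-conducting flows in several dimensions, and they obtain it by adding a resistive magnetic field. To our knowledge, every global result for multi-dimensional compressible MHD near a uniform field assumes viscosity, resistivity or friction.

\smallskip\noindent\textbf{4. General systems.}
The general theory of partially dissipative systems \cite{Ka,SK,HN,Yo} requires the Shizuta--Kawashima condition: no plane wave may be undamped. System \eqref{mhd} violates it. Beauchard and Zuazua \cite{BZ} related the condition to the Kalman rank condition. They showed that it fails either in all directions or only on an algebraic null set, and that linear solutions still decay in the second case. Nonlinear results without the condition \cite{MN,QW,BN} rely on special structure of the nonlinearity. We know of no general nonlinear theorem for the second case.

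\smallskip
The aim of this paper is to solve \eqref{mhd} globally near a uniform field, and to prove such a general theorem on the torus. Fix $n\in\R^d\setminus\{0\}$ and set
\[
U=(\rho-1,\,u,\,B-n,\,T-1),
\]
\[
\Phi(U)=\Big(\rho-1,\ \rho u,\ B-n,\ c_v(\rho T-1)+\tfrac12\rho|u|^2+\tfrac12(|B|^2-|n|^2)\Big).
\]
We assume that the data have the mass, momentum, mean field and energy of the equilibrium:
\begin{equation}\label{mean}
\dv B_0=0,\qquad \int_{\T^d}\Phi(U_0)\,dx=0 .
\end{equation}
A vector $w$ is \emph{Diophantine with exponent $r$} if $|w\cdot k|\ge c|k|^{-r}$ for some $c>0$ and all $k\in\Z^d\setminus\{0\}$. For any $r>d-1$, almost every vector has this property. We consider three settings.

\begin{itemize}
\item[(I)] $d=2$, $0\le\sigma\le1$, and $n$ is Diophantine with exponent $r$.
\item[(II)] $d=2$, $0<\sigma\le1$, $n=\lambda e_2$, and the data satisfy \eqref{sym} and \eqref{flux} below.
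\item[(III)] $d=3$, $0\le\sigma\le1$, and $n$, $\Omega$, $\Omega\times n$ are Diophantine with exponent $r$.
\end{itemize}
The symmetry in (II) is
\begin{equation}\label{sym}
\begin{split}
&u_1,B_1\ \text{are odd in }x_1,\qquad \rho,T,u_2,B_2\ \text{are even in }x_1,\\
&u_2,B_1\ \text{are odd in }x_2,\qquad \rho,T,u_1,B_2\ \text{are even in }x_2.
\end{split}
\end{equation}
For the second condition, write $B=\lambda(-\partial_2\varphi,\partial_1\varphi)$, where $\varphi=x_1+\tilde\varphi$ and $\tilde\varphi$ is periodic with mean zero. We require
\begin{equation}\label{flux}
\int_{\T^2}\rho\,h(\varphi)\,dx=\int_{\T^2}h(x_1)\,dx\quad\text{for every smooth $2\pi$-periodic }h.
\end{equation}
This says that the mass between two field lines is proportional to the flux between them. It holds, for example, if $\rho_0=1$ and $B_0=n$, and it places no restriction on $u_0$ or $T_0$. Setting (III) covers almost every pair $(n,\Omega)$ when $r>2$, because $(n,\Omega)\mapsto\Omega\times n$ is a submersion where it does not vanish.

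\begin{theorem}\label{thm1}
Let $\beta=2r+2$ in {\rm(I)} and $\beta=2$ in {\rm(II)}. In {\rm(III)} let $\beta\ge2$ be the number, depending only on $r$, given by Proposition \ref{prop1}. For every integer $s>\beta+6$ there are $\epsilon,C>0$ such that, if \eqref{mean} holds and $\|U_0\|_{H^s}\le\epsilon$, then \eqref{mhd} has a unique global classical solution $U\in L^\infty([0,\infty);H^s)\cap C([0,\infty);H^{s-1})$. Moreover,
\[
\|U(t)\|_{H^s}+(1+t)^{(s-6)/\beta}\|U(t)\|_{H^4}\le C\|U_0\|_{H^s},\qquad t\ge0 .
\]
\end{theorem}

In particular, in two dimensions smallness in $H^{11}$ suffices for almost every $n$.

We now place \eqref{mhd} in a general class. Let $U=(V,W)\in\R^N$, and let $X_l=a_l(U)\cdot\nabla$ be finitely many vector fields. Consider
\begin{equation}\label{gen}
A^0(U)U_t+\sum_{j=1}^dA^j(U)\partial_jU+G(U)
=\begin{pmatrix}0\\ \sum_{l,l'}X_l\big(K^{ll'}(U)X_{l'}W\big)+H(U)[XU,XW]\end{pmatrix}.
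\end{equation}
All coefficients are smooth near $U=0$, and $H(U)$ is bilinear. We assume that $A^0,\dots,A^d$ are symmetric, that $A^0$ is positive definite, and that for real vectors $y$, $w_l$
\begin{equation}\label{pos}
G(0)=0,\qquad G'(0)y\cdot y\ge0,\qquad \sum_{l,l'}K^{ll'}(0)w_{l'}\cdot w_l\ge c\sum_l|w_l|^2 .
\end{equation}
If $W$ is absent, \eqref{gen} is a symmetric hyperbolic system with a source. If $X_l=\partial_l$, it is a hyperbolic--parabolic system.

To write \eqref{mhd} in this form, multiply its first equation by $T/\rho$ and its last by $1/T$. The first order part is then symmetric, with $A^0=\operatorname{diag}(T/\rho,\rho I,I,c_v\rho/T)$. Take $W=T-1$. The vector fields are $\partial_1,\dots,\partial_d$ if $\sigma>0$, together with $X=B\cdot\nabla$ if $\sigma<1$. Indeed, when $\dv B=0$, for any function $\chi$
\[
T^{-1}\dv(\chi B\,XT)=X(\chi T^{-1}XT)+\chi T^{-2}(XT)^2 ,
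\]
and the same identity holds for the isotropic part. The constraint persists, since the induction equation gives $\partial_t\dv B+\dv(u\dv B)=0$.

The linearization of \eqref{gen} at frequency $\xi$ is $y_t+L(\xi)y=0$, where
\[
A^0(0)L(\xi)=i\sum_j\xi_jA^j(0)+G'(0)+\operatorname{diag}\Big(0,\sum_{l,l'}(a_l(0)\cdot\xi)(a_{l'}(0)\cdot\xi)K^{ll'}(0)\Big).
\]
We give $\mathbb C^N$ the scalar product $\langle y,y'\rangle=A^0(0)y\cdot\overline{y'}$. Let $\N(\xi)$ be the space of \emph{undamped modes}, that is, the span of the eigenvectors of $L(\xi)$ with eigenvalues in $i\R$. The Shizuta--Kawashima condition is that $\N(\xi)=\{0\}$ for all $\xi\ne0$. We assume much less.

\begin{itemize}
\item[(A1)] There is a matrix polynomial $P(\xi)$, possibly zero, with $\ker P(\xi)\perp\N(\xi)$ for almost every $\xi$. The constraint $P(-i\nabla)U=0$ is preserved by \eqref{gen}.
\item[(A2)] There is a smooth map $\Phi$ with $\Phi(0)=0$ and $\ker\Phi'(0)\perp\N(0)$. For solutions obeying the constraint, the condition $\int\Phi(U)\,dx=0$ is preserved.
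\end{itemize}
Hypothesis (A2) only fixes the limit state. For conservation laws, $\Phi$ is the vector of conserved densities. When $P=0$, (A1) is equivalent to $\N(\xi)=\{0\}$ for \emph{one} frequency $\xi$; see \eqref{kal}. If this fails, the linearized system has undamped waves at every frequency on every torus.

\begin{theorem}\label{thm2}
Assume \eqref{pos}, {\rm(A1)} and {\rm(A2)}. Let $d\ge1$, $m=[d/2]+3$ and $\beta=4(d+2)N^2$. For almost every $M\in GL_d(\R)$, the following holds on the torus with frequency lattice $M\Z^d$. For every integer $s>\beta+m+2$ there are $\epsilon,C>0$ such that, if
\[
P(-i\nabla)U_0=0,\qquad \int\Phi(U_0)\,dx=0,\qquad \|U_0\|_{H^s}\le\epsilon,
\]
then \eqref{gen} has a unique global classical solution in the class of Theorem \ref{thm1}, and
\[
\|U(t)\|_{H^s}+(1+t)^{(s-m-2)/\beta}\|U(t)\|_{H^m}\le C\|U_0\|_{H^s}.
\]
\end{theorem}

The strategy comes from Zhou and Zhu \cite{ZZ}. In their problem, diffusion of one unknown controls a single directional derivative of the other. Symmetry removes the modes which this derivative misses, and the Poincar\'e inequality recovers the rest with a loss of regularity. A bounded high order energy pays for the loss, while a time-weighted low order energy makes the nonlinearity integrable in time. A scheme with two such energies also appears in Guo and Tice \cite{GT}.

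Here the chain is longer. The temperature controls $\rho$ and $\dv u$. Through the momentum equation, these control the components of $u$ and $B-n$ along $n$. To recover the whole solution we need Poincar\'e inequalities both along and across the field. They are supplied by symmetry as in \cite{ZZ}, or by the Diophantine condition as in \cite{CZZ}. In three dimensions the Coriolis force connects the Alfv\'en waves to this chain. There is one further difficulty when $\sigma=0$: the direction of diffusion depends on the undamped unknown $B$. We avoid losing derivatives by keeping the operator in the form $X(\chi X\,\cdot)$.

\begin{remark}\rm
Some restriction on $n$ is necessary. Let $\sigma=0$ and suppose $n\cdot k=0$ for some $k\in\Z^d\setminus\{0\}$, with $\Omega=0$. Take $\rho_0=1$, $B_0=n$, $u_0=\epsilon k\sin(k\cdot x)$, and the constant $T_0$ determined by \eqref{mean}. The solution depends only on $t$ and $k\cdot x$, with $q=0$, $B=\rho n$ and $T=T_0\rho^{1/c_v}$. It solves the one-dimensional isentropic Euler equations with pressure $T_0\rho^{1+1/c_v}+\frac12|n|^2\rho^2$, so it breaks down in finite time \cite{Lax}. Thus $\sigma>0$ is needed in (II), and ``almost every'' cannot be replaced by ``every'' in Theorem \ref{thm2}.
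\end{remark}

\begin{remark}\rm
Rotation is necessary for decay when $d=3$. Let $\Omega=0$, let $k\in\Z^3$ not be parallel to $n$, and let $n'$ be the projection of $n$ on $k^\perp$. Choose a small nonzero periodic curve $b$ in $k^\perp$ with mean zero and $|n'+b|$ constant. Then $u=B-n=b(k\cdot(x+tn))$, with $\rho$ and $T$ constant, is an exact Alfv\'en wave that does not decay. Our results say nothing about global existence in that case, about the gas without magnetic field, or about the whole space.
\end{remark}

\section{Preliminary}

We write $\|\cdot\|_s$ for the $H^s$ norm and $\|\cdot\|_\infty$ for the $L^\infty$ norm. Throughout, $m=[d/2]+3$, so that $H^m\subset W^{2,\infty}$, and $m=4$ for $d=2,3$.

By \eqref{pos}, $D=\frac12(L+L^*)\ge0$. If $Ly=i\omega y$ with $\omega$ real, then $Dy=0$, and hence $L^*y=-i\omega y$. Therefore the orthogonal projection onto any span of such eigenvectors commutes with $L$. Moreover,
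\begin{equation}\label{kal}
\N(\xi)=\ker\K(\xi),\qquad \K(\xi)y=(Dy,DLy,\dots,DL^{N-1}y).
\end{equation}
Indeed, $\ker\K$ is the largest $L$-invariant subspace of $\ker D$, and $L$ is skew-adjoint on it. This is the Kalman formulation of \cite{BZ}. The entries of $\K$ are polynomials in $\xi$, so $\K$ attains its maximal rank off an algebraic null set.

In each setting we shall choose orthogonal projections $\Pi(k)$ that commute with $L(k)$, and prove
\begin{equation}\label{poin}
|y|\lesssim(1+|k|)^\beta\,|(L(k)+i\omega)y|\qquad\text{for all }\omega\in\R,\ y\in\ker\Pi(k),
\end{equation}
uniformly over the frequency lattice. This is our Poincar\'e inequality with loss.

For \eqref{mhd} write $y=(\varrho,v,b,\theta)$. We take $\Pi(0)=I$. For $k\ne0$ we let $\Pi(k)$ project onto the null vector $(0,0,k,0)$ of $L(k)$, with two exceptions in (II):
\begin{itemize}
\item if $k=(0,k_2)$, then $\ker\Pi(k)=\{v_1=b_1=b_2=0\}$;
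\item if $k=(k_1,0)$, then $\ker\Pi(k)=\{v_2=b_1=\lambda\varrho-b_2=0\}$.
\end{itemize}
Equations \eqref{e1}--\eqref{e4} below show that the ranges of these two projections are also spanned by undamped modes.

\begin{proposition}\label{prop1}
Inequality \eqref{poin} holds with $\beta=2r+2$ in {\rm(I)}, with $\beta=2$ in {\rm(II)}, and with some $\beta\geq2$ depending only on $r$ in {\rm(III)}.
\end{proposition}

\begin{proof}
Let $k\ne0$, $y\in\ker\Pi(k)$ and $f=(L(k)+i\omega)y$. In all cases $k\cdot b=0$. Put
\[
\kp=n\cdot k,\qquad \kappa_k=\kappa(1,1)\big(\sigma|k|^2+(1-\sigma)\kp^2/|n|^2\big),
\]
so that $\kp^2\lesssim\kappa_k\lesssim|k|^2$. The equations are
\begin{align}
\omega\varrho+k\cdot v&=O(|f|),\label{e1}\\
\omega v+k(\varrho+\theta+n\cdot b)-\kp b-i\,\Omega\times v&=O(|f|),\label{e2}\\
\omega b-\kp v+n(k\cdot v)&=O(|f|),\label{e3}\\
(c_v\omega-i\kappa_k)\theta+k\cdot v&=O(|f|).\label{e4}
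\end{align}
The real part of $\langle f,y\rangle$ gives
\begin{equation}\label{diss}
\kappa_k|\theta|^2\le|f||y|.
\end{equation}
By \eqref{e1}--\eqref{e3}, $|\omega||(\varrho,v,b)|\lesssim|k||y|+|f|$. Hence, for a large constant $C_0$,
\begin{equation}\label{large}
|y|\lesssim|\theta|+|f|/|k|\qquad\text{if }|\omega|\ge C_0|k|.
\end{equation}

\emph{Step 1: $d=2$, away from the degenerate directions.} Let $k_\perp=n_1k_2-n_2k_1$ and assume $\kp k_\perp\ne0$. We claim that
\begin{equation}\label{claim}
|y|\lesssim\frac{|k|}{|k_\perp|}\,\eta,\qquad \eta=\Big(1+\frac{\kappa_k}{|\kp|}\Big)|\theta|+\frac{|f|}{|\kp|}.
\end{equation}
For $|\omega|\ge C_0|k|$ this follows from \eqref{large}.

Suppose $|\omega|\le c_0|\kp|$. Equations \eqref{e1} and \eqref{e3} give $|\kp||v|\lesssim|\omega||y|+|f|$. The component of \eqref{e2} orthogonal to $k$ gives the same bound for $|\kp||b|$. The component along $k$ gives
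\[
|\varrho|\lesssim|\theta|+|b|+(|\omega||y|+|f|)/|k|.
\]
Thus $|y|\lesssim c_0|y|+\eta$, and \eqref{claim} follows if $c_0$ is fixed small enough.

Suppose finally that $c_0|\kp|\le|\omega|\le C_0|k|$. Subtracting \eqref{e4} from \eqref{e1}, we get $|\varrho|\lesssim\eta$. Then \eqref{e1} gives $|k\cdot v|\lesssim|k|\eta$. The products of \eqref{e2} with $n$ and with $k/|k|^2$ are
\[
\omega\,n\cdot v+\kp(\varrho+\theta)=O(|f|),\qquad
\frac{\omega\,k\cdot v}{|k|^2}+\varrho+\theta+n\cdot b=O\Big(\frac{|f|}{|k|}\Big).
\]
Hence $|n\cdot v|+|n\cdot b|\lesssim\eta$. So the components of $v$ and $b$ along both $n$ and $k$ are $O(\eta)$. The sine of the angle between $n$ and $k$ is $|k_\perp|/(|n||k|)$, which proves \eqref{claim}.

By \eqref{diss} and the bounds on $\kappa_k$, we have $\eta\lesssim|k||\kp|^{-1}\big(|f|+|f|^{1/2}|y|^{1/2}\big)$. Young's inequality now yields
\[
|y|\lesssim\frac{|k|^4}{\kp^2k_\perp^2}|f|\lesssim\frac{|k|^2}{\min(\kp^2,k_\perp^2)}|f|,
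\]
because $\kp^2+k_\perp^2=|n|^2|k|^2$. In (I), the Diophantine condition at $k$ and at $(k_2,-k_1)$ bounds the minimum below by $c|k|^{-2r}$. In (II), for $k_1k_2\ne0$, the minimum is at least $\lambda^2$.

\emph{Step 2: the axes in {\rm(II)}.} If $k=(0,j)$, put $(z,w,\gamma)=(\varrho,v_2,1)$. If $k=(j,0)$, put $(z,w,\gamma)=(\varrho,v_1,1+\lambda^2)$. In both cases $|y|\sim|z|+|w|+|\theta|$, and $\kappa_k\sim j^2$ since $\sigma>0$. Equations \eqref{e2} and \eqref{e4} give
\[
\omega w+j(\gamma z+\theta)=O(|f|),\qquad (c_v\omega-i\kappa_k)\theta+jw=O(|f|).
\]
For $|\omega|\le C_0|j|$, the second relation gives $|w|\lesssim|j\theta|+|f|$, and the first gives the same bound for $z$. Together with \eqref{large} and \eqref{diss}, this shows that $|y|\lesssim|f|$.

\emph{Step 3: $d=3$.} Write $x\approx x'$ if $|x-x'|\lesssim|k|^p(|f|+|\theta|)$ for some $p$ depending only on $r$. By \eqref{diss}, $|\theta|\lesssim|k|^r|f|^{1/2}|y|^{1/2}$, so it suffices to prove $y\approx0$. By \eqref{large} we may assume $|\omega|\le C_0|k|$. Then \eqref{e4} gives $k\cdot v\approx0$, and \eqref{e3} gives $\kp v\approx\omega b$.

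Suppose $|\omega|\le c_0\min(1,\kp^2)$. The component of \eqref{e2} orthogonal to $k$ gives $|\kp||b|\lesssim|v|+|f|$. Therefore
\[
\kp^2|b|\lesssim|\omega||b|+|k|^p(|f|+|\theta|).
\]
For small $c_0$ we obtain $b\approx0$, then $v\approx0$, and finally $\varrho\approx0$ from \eqref{e2}.

Otherwise $|\omega|\gtrsim|k|^{-2r}$. Then $\varrho\approx0$ by \eqref{e1}, and $b\approx\kp v/\omega$. Let $e=k/|k|$, complete it to a right-handed orthonormal basis $(e',e'',e)$, and put $h_\pm=(e'\pm ie'')/\sqrt2$. Then $ie\times h_\pm=\pm h_\pm$, and $v\approx v_+h_++v_-h_-$ for some scalars $v_\pm$. The component of \eqref{e2} orthogonal to $k$ becomes
\[
\big(\omega-\kp^2/\omega\mp\Omega\cdot e\big)v_\pm\approx0 .
\]
One of these two factors has modulus at least $|\Omega\cdot e|\gtrsim|k|^{-r-1}$. Hence $v\approx v_\pm h_\pm$ for one choice of sign. Since $-ie\cdot(\Omega\times h_\pm)=\pm\Omega\cdot h_\pm$, the component of \eqref{e2} along $e$ gives
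\[
(w\cdot h_\pm)\,v_\pm\approx0,\qquad w=\frac{|k|\kp}{\omega}\,n\pm\Omega .
\]
The vector $w$ is real, so
\[
\sqrt2\,|w\cdot h_\pm|=|e\times w|\ge\frac{|n\cdot(e\times w)|}{|n|}=\frac{|e\cdot(\Omega\times n)|}{|n|}\gtrsim|k|^{-r-1}.
\]
Thus $v\approx0$ and $b\approx0$, which completes the proof.
\end{proof}

For Theorem \ref{thm2}, we let $\Pi(k)$ be the orthogonal projection onto $\N(k)$.

\begin{proposition}\label{prop2}
For almost every $M$, inequality \eqref{poin} holds on $M\Z^d$ with $\beta=4(d+2)N^2$.
\end{proposition}

\begin{proof}
At $k=0$ the inequality holds because $L(0)$ has no imaginary eigenvalue on $\N(0)^\perp$. Let $R$ be the maximal rank of $\K$. If $R=0$ there is nothing to prove. Otherwise let $p(\xi)$ be an $R\times R$ minor that is not identically zero. Its degree $g$ is at most $2N^2$. We claim that for almost every $M$
\begin{equation}\label{minor}
|p(k)|\gtrsim|k|^{-2dN^2}\qquad\text{for all }k\in M\Z^d\setminus\{0\}.
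\end{equation}
This is clear if $g=0$. If $g\ge1$, after a rotation $p$ contains the monomial $\xi_1^g$. Factoring $p$ in $\xi_1$, we see that $\{|p|\le\delta\}$ meets each line parallel to that axis in a set of length $O(\delta^{1/g})$. Let $M$ range over a ball of matrices and fix $j\in\Z^d\setminus\{0\}$. The image of Lebesgue measure under $M\mapsto Mj$ has density $O(|j|^{-d})$ and is supported in a ball of radius $O(|j|)$. So the set of $M$ with $|p(Mj)|\le|j|^{-2dN^2}$ has measure $O(|j|^{-1-d})$. These measures are summable, and $p(Mj)\ne0$ for all $j\neq0$ and almost every $M$. The Borel--Cantelli lemma gives \eqref{minor}.

For $k\ne0$, the product of the $R$ nonzero singular values of $\K(k)$ is at least $c|p(k)|$, and each of them is $O(|k|^{2N})$. By \eqref{kal},
\[
|y|\lesssim|k|^{2(d+1)N^2}|\K(k)y|\qquad\text{for }y\perp\N(k).
\]
Let $f=(L+i\omega)y$. If $|\omega|\ge2|L|+1$, then $|y|\lesssim|f|$. Otherwise $|\omega|\lesssim|k|^2$, and
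\[
L^jy=(-i\omega)^jy+O(|k|^{2j-2}|f|),\qquad |Dy|^2\le|D|\langle Dy,y\rangle\lesssim|k|^2|f||y|.
\]
Hence $|\K y|\lesssim|k|^{2N}(|f|+|f|^{1/2}|y|^{1/2})$, and Young's inequality gives \eqref{poin}.
\end{proof}

Let $\Pi$ be the Fourier multiplier with symbol $\Pi(k)$. The next proposition shows that the undamped part of a solution is quadratically small.

\begin{proposition}\label{prop3}
In the settings of Theorem \ref{thm1}, and for almost every $M$ in Theorem \ref{thm2}, any classical solution that remains small in $H^m$ satisfies
\begin{equation}\label{quad}
\|\Pi U(t)\|_{-1}\lesssim\|U(t)\|_m^2 .
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{mhd}, the mass, the mean field and the energy are conserved, and $\frac{d}{dt}\int\rho u=-\Omega\times\int\rho u$. Thus $\int\Phi(U)\,dx=0$ for all time, and here $\Phi'(0)$ is invertible. In both theorems $\Pi(0)$ therefore vanishes on $\ker\Phi'(0)$, and Taylor's formula gives
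\[
|\Pi(0)\hat U(0)|\lesssim|\Phi'(0)\hat U(0)|\lesssim\|U\|_0^2 .
\]
For $k\ne0$ we have $\Pi(k)\hat U(k)=0$ in Theorem \ref{thm2}, because almost every lattice has no nonzero point in the exceptional set of (A1). The same holds in (I), in (III), and off the axes in (II), because $\dv B=0$.

It remains to treat the axes in (II). Both reflections in \eqref{sym} map solutions to solutions, so \eqref{sym} persists by the uniqueness in Lemma \ref{lem1} below. Together with $\dv B=0$, it makes $\Pi(k)\hat U(k)$ vanish for $k=(0,k_2)$. For $k=(k_1,0)$ it leaves only the Fourier coefficient of $g=\lambda\rho-B_2$.

The induction equation says that $\varphi_t+u\cdot\nabla\varphi$ depends only on $t$. So $\varphi$ is transported up to an additive function of time, and \eqref{flux} persists. Also
\[
\int B_2h(\varphi)\,dx=\lambda\int\partial_1\varphi\,h(\varphi)\,dx=\lambda\int h(x_1)\,dx .
\]
Hence $\int g\,h(\varphi)\,dx=0$. Since $|\partial_1\tilde\varphi|\le\frac12$, a change of variable in $x_1$ gives
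\[
\Big|\int g\,h(x_1)\,dx\Big|=\Big|\int g\,\big(h(x_1)-h(x_1+\tilde\varphi)\big)dx\Big|
\lesssim\|g\|_0\|\tilde\varphi\|_\infty\|h'\|_0\lesssim\|U\|_m^2\|h'\|_0 .
\]
By duality, $\|\int g\,dx_2\|_{-1}\lesssim\|U\|_m^2$. This proves \eqref{quad}.
\end{proof}

We can now define the two energies. In both theorems
\[
\nu=\frac{s-m-2}{\beta}>1,\qquad s\ge2m+1 .
\]
Set
\begin{equation}\label{energies}
\E_0(t)=\sup_{0\le\tau\le t}\|U(\tau)\|_s^2,\qquad
\E_1(t)=\sup_{0\le\tau\le t}(1+\tau)^{2\nu}\|U(\tau)\|_m^2 .
\end{equation}
We shall use the standard inequalities \cite[Ch.~13]{Ta}, valid for $|\alpha|\le s$, smooth $h$ and small $\|U\|_\infty$:
\begin{equation}\label{moser}
\begin{gathered}
\|fg\|_s\lesssim\|f\|_\infty\|g\|_s+\|f\|_s\|g\|_\infty,\qquad \|h(U)-h(0)\|_s\lesssim\|U\|_s,\\
\|[\pa,f]g\|_0\lesssim\|\nabla f\|_\infty\|g\|_{s-1}+\|\nabla f\|_{s-1}\|g\|_\infty .
\end{gathered}
\end{equation}

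\section{Energy estimate and the proof of the main results}

\subsection{\textit{A priori} estimate}
We begin with the high order energy. The diffusion may be degenerate, so we prove local existence at the same time. Let
\[
E(t)=\sum_{|\alpha|\le s}\int A^0(U)\pa U\cdot\pa U\,dx\sim\|U(t)\|_s^2 .
\]

\begin{lemma}\label{lem1}
There is $\delta>0$ such that, if $\|U_0\|_s\le\delta$, then \eqref{gen} has a unique solution $U\in L^\infty([0,1];H^s)\cap C([0,1];H^{s-1})$. It satisfies $\|U(t)\|_s\lesssim\|U_0\|_s$ and
\begin{equation}\label{high}
E(t)\le E(0)\exp\Big(C\int_0^t\|U(\tau)\|_m\,d\tau\Big),\qquad 0\le t\le1 .
\end{equation}
\end{lemma}

\begin{proof}
For $0<\varepsilon\le1$, mollify the data and replace $U_t$ in \eqref{gen} by $Z=U_t-\varepsilon\Delta U$. By \eqref{pos}, the new quasilinear system is parabolic in the sense of Petrowski for small $U$. It therefore has a smooth local solution, which continues as long as its $H^s$ norm stays small \cite[Ch.~15]{Ta}. We estimate this solution uniformly in $\varepsilon$. Put
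\[
\mathsf a=\|U\|_{W^{2,\infty}},\qquad \mathsf e=\|U\|_s,\qquad
\D^2=\sum_{|\alpha|\le s}\sum_l\|X_l\pa W\|_0^2,\qquad Y_l=\sum_{l'}K^{ll'}(U)X_{l'}W .
\]
By \eqref{moser},
\begin{equation}\label{comm}
\|[\pa,X_l]g\|_0\lesssim\mathsf a\|g\|_s+\mathsf e\|\nabla g\|_\infty .
\end{equation}
It follows that
\begin{equation}\label{Y}
\begin{gathered}
\|XW\|_s+\|Y\|_s\lesssim\D+\mathsf{ae},\qquad \|XW\|_{W^{1,\infty}}+\|Y\|_{W^{1,\infty}}\lesssim\mathsf a,\\
\Big\|\pa Y_l-\sum_{l'}K^{ll'}(U)X_{l'}\pa W\Big\|_0\lesssim\mathsf{ae}.
\end{gathered}
\end{equation}
The equation then gives
\begin{equation}\label{Z}
\|Z\|_\infty+\|U_t\|_\infty\lesssim\mathsf a,\qquad \|Z\|_{s-1}\lesssim\mathsf e+\D .
\end{equation}

Apply $\pa$ to the system, multiply by $\pa U$, integrate, and sum over $|\alpha|\le s$. We obtain $\frac12E'=M_1+M_2+M_3+M_4$, where, with all sums understood,
\begin{align*}
M_1&=\int\Big(\tfrac12\partial_t(A^0(U))\pa U+\varepsilon A^0\Delta\pa U-[\pa,A^0]Z\Big)\cdot\pa U\,dx,\\
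M_2&=-\int\pa\big(A^j\partial_jU+G(U)\big)\cdot\pa U\,dx,\\
M_3&=\int\pa(X_lY_l)\cdot\pa W\,dx,\\
M_4&=\int\pa\big(H(U)[XU,XW]\big)\cdot\pa W\,dx .
\end{align*}

In $M_1$, integration by parts bounds the middle term above by $\frac\varepsilon2\int\Delta(A^0(U))\pa U\cdot\pa U\,dx$. With \eqref{moser} and \eqref{Z}, this gives
\[
M_1\le C\mathsf{ae}(\mathsf e+\D).
\]
For $M_2$ we use the symmetry of $A^j$, the sign of $G'(0)$, and the bound $\|G(U)-G'(0)U\|_s\lesssim\mathsf{ae}$. We get
\[
M_2\le C\mathsf{ae}^2 .
\]
In $M_3$ we integrate by parts only along $X_l$:
\[
M_3=\int[\pa,X_l]Y_l\cdot\pa W\,dx-\int\pa Y_l\cdot\big(X_l\pa W+\dv(a_l(U))\,\pa W\big)dx .
\]
By \eqref{comm}, \eqref{Y} and \eqref{pos},
\[
M_3\le-c\D^2+C\mathsf{ae}(\mathsf e+\D).
\]
For $M_4$ write $H(U)[XU,XW]=\sum_lh_lX_lU$. The matrices $h_l$ are linear in $XW$, so they obey the same $H^s$ and $W^{1,\infty}$ bounds as $Y$. By \eqref{moser} and \eqref{comm},
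\[
\|\pa(h_lX_lU)-h_lX_l\pa U\|_0\lesssim\mathsf a(\mathsf e+\D).
\]
The remaining term is
\[
\int h_lX_l\pa U\cdot\pa W\,dx=-\int\pa U\cdot\big(X_l+\dv(a_l(U))\big)\big(h_l^{\top}\pa W\big)dx .
\]
Hence
\[
|M_4|\le C\mathsf{ae}(\mathsf e+\D).
\]

Adding the four estimates and using Young's inequality, we find
\[
E'+c\D^2\le C\|U\|_mE\le CE^{3/2}.
\]
For small $\delta$, the approximate solutions therefore exist on $[0,1]$, are bounded in $H^s$, and satisfy \eqref{high}. Their time derivatives are bounded in $H^{s-2}$. So a subsequence converges in $C([0,1];H^{s-1})$ to a solution of \eqref{gen}. Inequality \eqref{high} passes to the limit by weak lower semicontinuity, since the mollified data converge in $H^s$.

For uniqueness, let $U'$ be another solution and set $\dot U=U-U'$, $\dot W=W-W'$. Take the vector fields $X_l$ associated with $U$. The difference of the right hand sides of \eqref{gen} has the form
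\[
X_l\big(K^{ll'}(U)X_{l'}\dot W+O(|\dot U|)\big)+h_lX_l\dot U+h_l'X_l\dot W+O(|\dot U|),
\]
with Lipschitz matrices $h_l$, $h'_l$. Integrating by parts along $X_l$ as above gives
\[
\frac{d}{dt}\int A^0(U)\dot U\cdot\dot U\,dx+c\|X\dot W\|_0^2\lesssim\|\dot U\|_0\big(\|\dot U\|_0+\|X\dot W\|_0\big).
\]
By Gronwall's inequality, $\dot U=0$.
\end{proof}

We turn to the low order energy.

\begin{lemma}\label{lem2}
Assume \eqref{poin} and \eqref{quad}. As long as $\E_0(t)$ is small,
\begin{equation}\label{low}
\E_1(t)\lesssim\E_0(0)+\E_0^{1/2}(t)\E_1(t).
\end{equation}
\end{lemma}

\begin{proof}
We use the following theorem of Wei \cite{Wei}. If $\mathcal H$ is an m-accretive operator on a Hilbert space, and $\|(\mathcal H+i\omega)y\|\ge\Psi\|y\|$ for all real $\omega$ and all $y$ in its domain, then $\|e^{-t\mathcal H}\|\le e^{\pi/2-t\Psi}$. Applied to $L(k)$ on $\ker\Pi(k)$, it turns \eqref{poin} into
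\begin{equation}\label{semi}
\big|e^{-tL(k)}(I-\Pi(k))\big|\lesssim e^{-ct(1+|k|)^{-\beta}}\lesssim(1+t)^{-\nu}(1+|k|)^{s-2-m}.
\end{equation}

Write \eqref{gen} as $U_t+L(-i\nabla)U=F$. The remainder $F$ is a sum of terms $h(U)\,\partial^\alpha U\,\partial^{\alpha'}U$ with $h$ smooth and $|\alpha|+|\alpha'|\le2$. By \eqref{moser},
\[
\|F(\tau)\|_{s-2}\lesssim\|U\|_{W^{2,\infty}}\|U\|_s\lesssim(1+\tau)^{-\nu}\E_0^{1/2}(t)\E_1^{1/2}(t),\qquad \tau\le t .
\]
Since $\Pi$ commutes with $L$, Duhamel's formula and \eqref{semi} give
\begin{equation}\label{damped}
\begin{split}
\|(I-\Pi)U(t)\|_m&\lesssim(1+t)^{-\nu}\|U_0\|_s+\int_0^t(1+t-\tau)^{-\nu}\|F(\tau)\|_{s-2}\,d\tau\\
&\lesssim(1+t)^{-\nu}\big(\E_0^{1/2}(0)+\E_0^{1/2}(t)\E_1^{1/2}(t)\big).
\end{split}
\end{equation}
In the last step we used $\nu>1$.

For the undamped part we interpolate, using \eqref{quad} and $s\ge2m+1$:
\begin{equation}\label{undamped}
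\|\Pi U(t)\|_m\le\|\Pi U\|_{-1}^{1/2}\|\Pi U\|_{2m+1}^{1/2}\lesssim\|U\|_m\|U\|_s^{1/2}\le(1+t)^{-\nu}\E_0^{1/4}(t)\E_1^{1/2}(t).
\end{equation}
Adding \eqref{damped} and \eqref{undamped} and taking the supremum in time proves \eqref{low}.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
By Propositions \ref{prop1}--\ref{prop3}, both \eqref{poin} and \eqref{quad} hold in the settings of Theorem \ref{thm1}, and for almost every $M$ in Theorem \ref{thm2}.

Let $\|U_0\|_s\le\epsilon$. We apply Lemma \ref{lem1} on successive unit intervals, which is possible as long as $\|U\|_s\le\delta$ at the integer times. The inequalities \eqref{high} on these intervals multiply. Since $\nu>1$, on the whole interval of existence we have
\begin{equation}\label{E0}
\E_0(t)\le C_1\E_0(0)\exp\big(C_1\E_1^{1/2}(t)\big).
\end{equation}

The function $\E_1$ is continuous, and $\E_1(0)\le\epsilon^2$. As long as $\E_1(t)\le1$, inequality \eqref{E0} gives $\E_0(t)\le C_2\E_0(0)\le C_2\epsilon^2$. For small $\epsilon$ the last term in \eqref{low} can then be absorbed, so that
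\[
\E_1(t)\le C_3\E_0(0)\le\tfrac12 .
\]
Thus $\E_1$ never reaches $1$, and $\E_0\le C_2\epsilon^2\le\delta^2$ throughout. The solution therefore extends to all times, with
\[
\E_0(t)+\E_1(t)\le(C_2+C_3)\|U_0\|_s^2 .
\]
This is the estimate claimed in both theorems. \qed

\begin{thebibliography}{99}

\bibitem{BZ} K. Beauchard and E. Zuazua, Large time asymptotics for partially dissipative hyperbolic systems, Arch. Ration. Mech. Anal. 199 (2011), 177--227.

\bibitem{BN} R. Bianchini and R. Natalini, Nonresonant bilinear forms for partially dissipative hyperbolic systems violating the Shizuta--Kawashima condition, J. Evol. Equ. 22 (2022).

\bibitem{Br} S. I. Braginskii, Transport processes in a plasma, Reviews of Plasma Physics 1 (1965), 205--311.

\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, Sci. China Math. 65 (2022), 309--318.

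\bibitem{DH} C. M. Dafermos and L. Hsiao, Development of singularities in solutions of the equations of nonlinear thermoelasticity, Quart. Appl. Math. 44 (1986), 463--474.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, Arch. Ration. Mech. Anal. 207 (2013), 459--531.

\bibitem{HN} B. Hanouzet and R. Natalini, Global existence of smooth solutions for partially dissipative hyperbolic systems with a convex entropy, Arch. Ration. Mech. Anal. 169 (2003), 89--117.

\bibitem{Ka} S. Kawashima, Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics, Thesis, Kyoto University, 1983.

\bibitem{Lax} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, J. Math. Phys. 5 (1964), 611--613.

\bibitem{LQ} J. Li and L. Qiao, Global well-posedness of the inviscid resistive isentropic compressible MHD system, arXiv:2508.13627.

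\bibitem{LLWX} L.-A. Li, Q. Li, J. Wu and X. Xu, Global stability of 3D compressible non-resistive MHD: hidden damping and rational background fields, arXiv:2609.14244.

\bibitem{MN} C. Mascia and R. Natalini, On relaxation hyperbolic systems violating the Shizuta--Kawashima condition, Arch. Ration. Mech. Anal. 195 (2010), 729--762.

\bibitem{QSWX} L. Qiao, J. Sun, J. Wu and F. Xu, Stabilization by a background magnetic field: global well-posedness of the full compressible viscous non-resistive MHD system without heat-conductivity, arXiv:2609.01488.

\bibitem{QWXZ} L. Qiao, J. Wu, F. Xu and X. Zhai, Stabilization by a background magnetic field: global well-posedness of the compressible isentropic ideal MHD equations with velocity damping, arXiv:2605.04462.

\bibitem{QW} P. Qu and Y. Wang, Global classical solutions to partially dissipative hyperbolic systems violating the Kawashima condition, J. Math. Pures Appl. 109 (2018), 93--146.

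\bibitem{SK} Y. Shizuta and S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, Hokkaido Math. J. 14 (1985), 249--275.

\bibitem{Sl} M. Slemrod, Global existence, uniqueness, and asymptotic stability of classical smooth solutions in one-dimensional non-linear thermoelasticity, Arch. Ration. Mech. Anal. 76 (1981), 97--133.

\bibitem{Ta} M. E. Taylor, Partial Differential Equations III: Nonlinear Equations, 2nd ed., Springer, 2011.

\bibitem{WX} Y. Wang and Z. Xin, Global well-posedness of the inviscid heat-conductive resistive compressible MHD in a strip domain, Commun. Math. Res. 38 (2022), 1--27.

\bibitem{Wei} D. Wei, Diffusion and mixing in fluid flow via the resolvent estimate, Sci. China Math. 64 (2021), 507--518.

\bibitem{WXZ} J. Wu, F. Xu and X. Zhai, Magnetic stabilization of compressible flows: global existence in 3D inviscid non-isentropic MHD equations, arXiv:2507.00888.

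\bibitem{WZhai} J. Wu and X. Zhai, Global small solutions to the 3D compressible viscous non-resistive MHD system, Math. Models Methods Appl. Sci. 33 (2023), 2629--2656.

\bibitem{WZhu} J. Wu and Y. Zhu, Global well-posedness for 2D non-resistive compressible MHD system in periodic domain, J. Funct. Anal. 283 (2022), 109602.

\bibitem{Yo} W.-A. Yong, Entropy and global existence for hyperbolic balance laws, Arch. Ration. Mech. Anal. 172 (2004), 247--266.

\bibitem{ZZ} Y. Zhou and Y. Zhu, Global classical solutions of 2D MHD system with only magnetic diffusion on periodic domain, J. Math. Phys. 59 (2018), 081505.

\end{thebibliography}

\end{document}
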